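\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}

\title[Lipschitz regularity under a volume condition]{Global Lipschitz regularity for anisotropic elliptic problems under a volume condition on the domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions to the homogeneous Dirichlet problem for the $p$-Laplacian are shown to be globally Lipschitz continuous in any bounded open set that fills at most one half of each ball centered on its boundary, up to an error satisfying a Dini condition. No smoothness, flatness or convexity of the boundary is assumed. The result holds for all $p>1$ and $n\ge2$, for data in $L^{n,1}$, for terms with natural growth in the gradient, and for anisotropic operators, in which case balls are replaced by suitable ellipsoids. The constant $1/2$ cannot be increased, and the Dini condition cannot be dropped.
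\end{abstract}

\maketitle

\section{Introduction}

We study the Dirichlet problem
\begin{equation}\label{P}
-\Delta_p^Hu=g(x,u,\nabla u)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
in the following setting:
\\ (i) $\Omega\subset\rn$, $n\ge 2$, is bounded and open;
\\ (ii) $\Delta_p^Hu=\frac1p\div(\nabla_\xi H^p(\nabla u))$, where $p>1$ and $H$ is a norm;
\\ (iii) $g$ is a Carath\'eodory function and, for some $\kappa\in\mathbb R$ and $f\geq 0$,
\begin{equation}\label{g}
|g(x,t,\xi)-\kappa H(\xi)^p|\le f(x).
\end{equation}
Our question is which property of $\Omega$ makes bounded solutions Lipschitz continuous up to the boundary.

For H\"older continuity there is a classical answer that involves only volumes: it is enough that the complement of $\Omega$ fill a fixed fraction of every ball centered on $\partial\Omega$ \cite{LU}. The known conditions for Lipschitz continuity in nonlinear problems are of a different nature. Smooth domains are covered by \cite{Li88}, and $C^{1,\rm Dini}$ domains by \cite{DZ} for the singular $p$-Laplacian. Cianchi and Maz'ya \cite{CM} treated convex domains, and Lipschitz domains with curvatures in $L^{(n-1,1)}$. Antonini and Cianchi \cite{AC} extended their theory to \eqref{P}, with the aim of finding minimal assumptions on $\Omega$ and $f$. Barrier methods apply if $\Omega$ lies on one side of a hyperplane up to a Dini error at every scale \cite{Wi,Sa,LZ,LXZ}, or if $\partial\Omega$ has mean curvature bounded below \cite{Se}.

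For the Laplacian, a criterion in terms of volumes does follow from the growth estimates of Huber \cite{Hu} and Friedland and Hayman \cite{FH}, which even work at a single boundary point. Those estimates rely on linearity and on spherical symmetrization. Here we obtain a volume criterion for every $p>1$ and for anisotropic operators.

We assume that $H\in C^3(\rn\setminus\{0\})$, which is one derivative more than in \cite{AC}, and that
\begin{equation}\label{ell}
\lambda|\eta|^2\le M_\xi\,\eta\cdot\eta\le\Lambda|\eta|^2,\qquad\text{where } M_\xi=\tfrac12\nabla^2H^2(\xi),
\end{equation}
for $\xi\neq0$ and $\eta\in\rn$, with $0<\lambda\le\Lambda$. Let $H_0$ be the dual norm, and let $W(x,r)=\{y:H_0(y-x)<r\}$ be the Wulff ball. If $H(\nu)=1$, set
\[
E_\nu=\{x:\ M_\nu^{-1}x\cdot x<1\}.
\]
This is the centered ellipsoid that osculates $\partial W(0,1)$ at the point with normal $\nu$. We call $(\bar x,\nu,r)$ a \emph{contact} of $\Omega$ if
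\[
\bar x\in\partial\Omega,\qquad H(\nu)=1,\qquad W(\bar x+r\nabla H(\nu),r)\subset\Omega .
\]
A \emph{modulus} is a function $\omega:(0,r_0]\to[0,\infty)$ such that $r^n\omega(r)$ is non-decreasing. Our only hypothesis on $\Omega$ is that
\begin{equation}\label{D}
|\Omega\cap(\bar x+rE_\nu)|\le\big(\tfrac12+\omega(r)\big)|rE_\nu|\quad\text{for every contact }(\bar x,\nu,r)\text{ with }r\le r_0 .
\end{equation}
For the Euclidean norm, \eqref{D} holds in particular if
\begin{equation}\label{DE}
|\Omega\cap B_r(\bar x)|\le\big(\tfrac12+\omega(r)\big)|B_r|\quad\text{for }\bar x\in\partial\Omega,\ r\le r_0 .
\end{equation}
Weak solutions to \eqref{P} are functions in $W^{1,p}_0(\Omega)$ that satisfy the equation when tested with $W^{1,p}_0(\Omega)\cap L^\infty(\Omega)$.

\begin{theorem}[Global Lipschitz regularity under a volume condition]\label{main}
Let $n\ge2$, $p>1$, and let $H$ be as above. Let $\Omega$ be a bounded open set satisfying \eqref{D} with a modulus $\omega$ such that
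\begin{equation}\label{dini}
\int_0^{r_0}\frac{\omega(r)}r\,dr<\infty .
\end{equation}
Assume \eqref{g} with $f\in L^{n,1}(\Omega)$. Then every bounded weak solution $u$ to \eqref{P} is Lipschitz continuous, and
\begin{equation}\label{est}
\|\nabla u\|_{L^\infty(\Omega)}\le c\,e^{\frac{2|\kappa|}{p-1}\|u\|_{L^\infty(\Omega)}}\,\|f\|_{L^{n,1}(\Omega)}^{\frac1{p-1}},
\end{equation}
where $c=c(n,p,H,\omega,r_0,|\Omega|)$. If $\kappa=0$, then $u$ need not be assumed bounded.
\end{theorem}

Condition \eqref{D} is one-sided and is preserved by finite intersections. It holds in the domains of \cite{CM,AC}, and also in sets that are far from any half-space.

\begin{corollary}[Admissible domains]\label{cor}
The conclusion of Theorem \ref{main} holds in each of the following cases.
\\ {\rm(a)} For some modulus $\omega_1$ satisfying \eqref{dini}, for every $\bar x\in\partial\Omega$ and every $r\le r_0$, there is a unit vector $e$ such that
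$\Omega\cap B_r(\bar x)\subset\{(x-\bar x)\cdot e>-r\omega_1(r)\}$. This includes convex domains.
\\ {\rm(b)} $\Omega$ is a Lipschitz domain with $\partial\Omega\in W^2L^{(n-1,1)}$.
\\ {\rm(c)} $H$ is Euclidean, $n=2k\ge4$, and $\Omega=\Xi(\mathcal C)\cap B_1$. Here $\mathcal C=\{(x,y)\in\mathbb R^k\times\mathbb R^k:|x|>|y|\}$, and $\Xi$ is a $C^{1,\alpha}$ diffeomorphism of $\rn$ with $\Xi(0)=0$ and $\nabla\Xi(0)=I$.
\end{corollary}

For $C^3$ norms, (a) and (b) contain the Dirichlet results of \cite[Theorems 1.1 and 1.4]{AC}, up to the form of the constant, and they allow $f\in L^{2,1}$ in the plane. The domain in (c) is not a graph near $0$, its tangent cone there lies in no half-space, and its boundary need not have curvatures in any function space.

\begin{remark}{\rm
The hypotheses are sharp already for the Laplacian. Reentrant wedges show that $1/2$ cannot be increased. A domain given by $x_n>-|x'|/|\log|x'||$ near $0$, and smooth elsewhere, satisfies \eqref{DE} with $\omega(r)=C/|\log r|$, and its torsion function is not Lipschitz continuous \cite{LZ}. We do not claim that \eqref{D} is necessary for an individual domain.}
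\end{remark}

\begin{remark}{\rm
There is no counterpart for the Neumann problem. The cone $\mathcal C\subset\mathbb R^4$ satisfies \eqref{DE} with $\omega=0$, see Section \ref{sec:ex}. On $\mathcal C\cap\mathbb S^3$, the function $x_1$ has mean zero and Rayleigh quotient $5/3<3$. Hence $\mathcal C$ carries a harmonic function with zero normal derivative that is homogeneous of a degree in $(0,1)$.}
\end{remark}

The proof touches the solution from above with a concave function of the distance to the boundary. Each point near the touching point is then the center of a Wulff ball contained in $\Omega$, whose radius is determined by the solution. A mean value formula shows that these balls fill more than half of a small ellipsoid, which contradicts \eqref{D}. The formula has quadratic errors of unknown sign, and they may be much larger than $\omega$. The main point is that moving the centers of the balls along the gradient gains a quadratic amount of volume, which absorbs them.

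The link between density $1/2$ and mean curvature is familiar from threshold dynamics \cite{Ev}. Envelopes of balls are used in the spirit of Caffarelli \cite{Ca}. The two-step comparison in Lemma \ref{approx} follows an idea of Kuusi and Mingione \cite{KM}.

\section{Background}

Unless otherwise stated, $c$ and $C$ denote positive constants depending only on $n$, $p$ and $H$. We write $z=(z',z_n)$ for points of $\rn$.

\subsection{The norm $H$ and its dual}
Set $\A=H^{p-1}\nabla H$, so that $\Delta_p^Hu=\div\A(\nabla u)$. By \eqref{ell}, the matrix $\nabla\A(\xi)$ is symmetric with eigenvalues comparable to $|\xi|^{p-2}$. Therefore,
\begin{equation}\label{mon}
\A(\xi)-\A(\eta)=a\,(\xi-\eta),\qquad c(|\xi|+|\eta|)^{p-2}I\le a\le C(|\xi|+|\eta|)^{p-2}I,
\end{equation}
where $a=\int_0^1\nabla\A(\eta+\tau(\xi-\eta))\,d\tau$. The norm $H_0$ is of class $C^2$ away from $0$, and its balls are strictly convex. The maps $\nabla H$ and $\nabla H_0$ are mutually inverse bijections between $\{H=1\}$ and $\{H_0=1\}$.

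We call $H$ \emph{normalized} if $M_{e_n}=I$. In this case $H(e_n)=H_0(e_n)=1$, $\nabla H(e_n)=\nabla H_0(e_n)=e_n$, and $E_{e_n}=B_1$. Moreover,
\begin{equation}\label{norm}
\nabla\A(e_n)=I+(p-2)e_n\otimes e_n,\qquad H_0(z)\le z_n+c_1|z'|^2\quad\text{if }z_n\ge\tfrac12 .
\end{equation}
If $H(\nu)=1$, choose $T=M_\nu^{1/2}R$, with $R$ orthogonal, such that $T^t\nu=e_n$. The norm $H((T^t)^{-1}\,\cdot\,)$ is normalized, its dual is $H_0(T\,\cdot\,)$, and
\[
TB_1=E_\nu,\qquad Te_n=\nabla H(\nu).
\]
All constants below are uniform over this compact family of normalized norms. We fix $\rho_0>0$ such that $B_{2\rho_0}\subset W(0,\frac12)$ for each of them.

\subsection{Function spaces}
Let $f^*$ be the decreasing rearrangement of $f$, and let $f^{**}(m)=\frac1m\int_0^mf^*$. We use
\[
\|f\|_{L^{n,1}}=\int_0^\infty m^{\frac1n-1}f^*(m)\,dm ,
\]
and $L^{(n,1)}$ is defined in the same way with $f^{**}$ in place of $f^*$. Fix exponents $s$ and $q$ such that
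\begin{equation}\label{sq}
1<s<\min\{p,p',n'\},\qquad \frac1q=1-\frac1s+\frac1n .
\end{equation}
Then $n/2<q<n$, and $q'$ is the Sobolev conjugate of $s$. Define
\[
F(r)=r^{1-\frac nq}\Big(\int_0^{r^n}f^*(m)^q\,dm\Big)^{1/q}.
\]
The function $r^nF(r)$ is non-decreasing. Since $f^*$ is non-increasing, $F(r)\le Cr^{1-n/q}\int_0^{r^n}m^{1/q-1}f^*(m)\,dm$. Hence, by $q<n$ and Fubini's theorem,
\begin{equation}\label{F}
\sup_{r>0} F(r)+\int_0^\infty\frac{F(r)}r\,dr\le C\|f\|_{L^{n,1}} .
\end{equation}

\subsection{Estimates for solutions}
We use three known results. Let $f\in L^{n,1}$.

If $u\in W^{1,p}_0(\Omega)$ and $-\Delta_p^Hu=f$, then \cite{Ta}
\begin{equation}\label{sup}
\|u\|_{L^\infty(\Omega)}\le C|\Omega|^{1/n}\|f\|_{L^{n,1}}^{\frac1{p-1}} .
\end{equation}

If $-\Delta_p^Hu=f$ in $B_{2R}$, then
\begin{equation}\label{int}
\|\nabla u\|_{L^\infty(B_R)}\le C\Big(R^{-1}\|u\|_{L^\infty(B_{2R})}+\|f\|_{L^{n,1}(B_{2R})}^{\frac1{p-1}}\Big).
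\end{equation}
This follows from the gradient bounds by the Riesz potential $I_1|f|$ in \cite[Theorem 1.1]{KM} for $p\ge2$ and in \cite[Theorem 1.3]{DZ} for $p<2$, combined with Caccioppoli's inequality and $\|I_1|f|\|_{L^\infty}\le C\|f\|_{L^{n,1}}$. For $p=2$ one first mollifies $\A$.

If $\Delta_p^Hv=0$ in $B_R$, then, for some $\alpha=\alpha(n,p,H)\in(0,1)$, see \cite{To,Li91},
\begin{equation}\label{c1a}
\|\nabla v\|_{L^\infty(B_{R/2})}+R^\alpha[\nabla v]_{C^\alpha(B_{R/2})}\le C\Big(\fint_{B_R}|\nabla v|^p\Big)^{1/p}.
\end{equation}

\subsection{Inner parallel sets}
Let $d(x)=\inf_{y\notin\Omega}H_0(x-y)$. If $(\bar x,\nu,r)$ is a contact, then so is $(\bar x,\nu,\rho)$ for $\rho<r$.

\begin{lemma}\label{par}
If $\Omega$ satisfies \eqref{D}, then so does $\Omega_\e=\{d>\e\}$, with the same modulus. The distance function of $\Omega_\e$ is $d-\e$.
\end{lemma}

\begin{proof}
The last assertion holds because $d$ is $1$-Lipschitz with respect to $H_0$ and decreases at unit speed along the segment to a nearest point.

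Let $(\bar y,\nu,r)$ be a contact of $\Omega_\e$, and set $x=\bar y+r\nabla H(\nu)$. Then $W(x,r+\e)\subset\Omega$. Choose $\bar x\notin\Omega$ with $H_0(\bar y-\bar x)=\e$. We have
\[
r+\e\le H_0(x-\bar x)\le H_0(x-\bar y)+H_0(\bar y-\bar x)=r+\e .
\]
Strict convexity gives $\bar y-\bar x=\e\nabla H(\nu)$. Thus $(\bar x,\nu,r)$ is a contact of $\Omega$. Since $\Omega_\e-(\bar y-\bar x)\subset\Omega$, we obtain $|\Omega_\e\cap(\bar y+rE_\nu)|\le|\Omega\cap(\bar x+rE_\nu)|$.
\end{proof}

\section{Problems with a right-hand side independent of the gradient}

Theorem \ref{main} will be deduced from the following pointwise estimate, in which the Dini condition is not assumed.

\begin{theorem}[Growth of the gradient at the boundary]\label{quant}
There exist positive constants $\omega_0$ and $C$, depending only on $n$, $p$ and $H$, with the following property. Let $\Omega$ be a bounded open set satisfying \eqref{D} with a modulus $\omega\le\omega_0$. Let $f\in L^{n,1}(\Omega)$, and let $u\in W^{1,p}_0(\Omega)$ solve $-\Delta_p^Hu=f$. Then, for a.e. $x\in\Omega$,
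\begin{equation}\label{qe}
\frac{|u(x)|}{d(x)}+|\nabla u(x)|\le C\Big(1+\frac{|\Omega|^{1/n}}{r_0}\Big)\exp\Big(C\int_{\min\{d(x),r_0\}}^{r_0}\frac{\omega(r)}r\,dr\Big)\|f\|_{L^{n,1}}^{\frac1{p-1}} .
\end{equation}
\end{theorem}

If \eqref{D} holds with $\omega=0$ for all radii, we may let $r_0\to\infty$. The resulting gradient bound does not depend on $\Omega$ at all.

\section{Estimates at a touching point}

In this section $H$ is normalized, $L\ge1$ is given, and constants may also depend on $L$. The first lemma replaces a solution by a smooth one, with an error that is linear in the datum.

\begin{lemma}\label{approx}
There exist $\delta\in(0,1)$, $\rho_*\in(0,\rho_0)$ and $C$ with the following property. Assume that $-\Delta_p^Hu=f$ in $B_{\rho_0}$, and that
\[
|\nabla u|\le L,\qquad u(z)-u(0)\le z_n+c_1|z|^2\quad\text{in }B_{\rho_0},\qquad \Phi:=\|f\|_{L^q(B_{\rho_0})}\le\delta .
\]
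Then there is $v\in C^2(B_{\rho_*})$ such that
\[
\Delta_p^Hv=0,\qquad|\nabla v-e_n|\le\tfrac12,\qquad|\nabla^2v|\le C,\qquad|u-v|\le C\Phi\qquad\text{in }B_{\rho_*}.
\]
\end{lemma}

\begin{proof}
For $\rho\le\rho_0$, let $v_\rho\in u+W^{1,p}_0(B_\rho)$ solve $\Delta_p^Hv_\rho=0$. Set $w_\rho=u-v_\rho$ and $X_\rho=\|\nabla w_\rho\|_{L^s(B_\rho)}$. Only two values of $\rho$ will be used, so constants may depend on $\rho$. Testing with $w_\rho$, and using \eqref{mon} and the Sobolev inequality, we get
\begin{equation}\label{en}
\int_{B_\rho}(|\nabla u|+|\nabla v_\rho|)^{p-2}|\nabla w_\rho|^2\,dz\le C\Phi X_\rho .
\end{equation}
If $p\le2$, the integrand is at least $c\min\{|\nabla w_\rho|^2,|\nabla w_\rho|^p\}$, because $|\nabla u|\le L$. Hence $X_\rho\le C(\Phi X_\rho)^{1/2}+C(\Phi X_\rho)^{1/p}$. If $p>2$, the integrand is at least $c|\nabla w_\rho|^p$. Therefore,
\begin{equation}\label{crude}
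X_\rho\le C\Phi\quad\text{if }p\le2,\qquad\quad\|\nabla w_\rho\|_{L^p(B_\rho)}\le C\Phi^{\frac1{p-1}}\quad\text{if }p>2 .
\end{equation}

Since $v_\rho$ minimizes $\int H^p(\nabla\,\cdot\,)$, estimate \eqref{c1a} bounds $\nabla v_\rho$ in $C^\alpha(B_{\rho/2})$. Thus $w_\rho$ has a bounded Lipschitz constant in $B_{\rho/2}$, and its $L^1$ norm is at most a positive power of $\Phi$, up to a constant. By interpolation, $|w_\rho|\le C\Phi^\beta$ in $B_{\rho/2}$ for some $\beta>0$. It follows that
\[
v_\rho(z)-v_\rho(0)\le z_n+c_1|z|^2+C\Phi^\beta\quad\text{in }B_{\rho/2}.
\]
Taking $z$ of length $h<\rho/2$ in the direction of $\nabla v_\rho(0)-e_n$ gives
\[
|\nabla v_\rho(0)-e_n|\le Ch^\alpha+C\Phi^\beta/h .
\]
So there is $\rho'<\rho/2$ such that, if $\delta$ is small,
\begin{equation}\label{nd}
|\nabla v_\rho-e_n|\le\tfrac12\quad\text{in }B_{\rho'} .
\end{equation}
Set $\rho_1=\rho_0'$, $\rho_2=\rho_1'$, $v=v_{\rho_1}$ and $w=w_{\rho_1}$.

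We claim that $X_{\rho_1}\le C\Phi$ also when $p>2$. Let $Z=B_{\rho_1}\cap\{|\nabla u|<\frac14\}$. By \eqref{nd}, $|\nabla w_{\rho_0}|\ge\frac14$ on $Z$. Hence $|Z|\le C\Phi^{p'}$ by \eqref{crude}. Outside $Z$ the weight in \eqref{en} is bounded below. Thus
\[
X_{\rho_1}\le C(\Phi X_{\rho_1})^{1/2}+|Z|^{\frac1s-\frac1p}\|\nabla w\|_{L^p(B_{\rho_1})}\le C(\Phi X_{\rho_1})^{1/2}+C\Phi^{p'/s}.
\]
The claim follows, since $s<p'$.

In $B_{\rho_2}$ we have $\frac12\le|\nabla u|+|\nabla v|\le L+2$. By \eqref{mon}, $w$ solves there a linear uniformly elliptic equation $-\div(a\nabla w)=f$. As $q>n/2$, the local maximum estimate \cite[Theorem 8.17]{GT} yields
\[
\sup_{B_{\rho_2/2}}|w|\le C\big(\|w\|_{L^s(B_{\rho_1})}+\Phi\big)\le C\Phi .
\]
Finally, the derivatives of $v$ solve
\begin{equation}\label{lin}
\div\big(\nabla\A(\nabla v)\nabla\partial_iv\big)=0\quad\text{in }B_{\rho_2}.
\end{equation}
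This equation is uniformly elliptic and has $C^\alpha$ coefficients. The Schauder estimates complete the proof, with $\rho_*=\rho_2/2$.
\end{proof}

The next lemma is the core of the paper. It bounds the concavity of a touching profile by the excess of volume.

\begin{lemma}\label{key}
Let $\delta$ be as in Lemma \ref{approx}. Let $\Omega$ be an open set such that $0\notin\Omega$, $W(e_n,1)\subset\Omega$, and
\begin{equation}\label{vol}
|\Omega\cap B_\rho|\le\tfrac12|B_\rho|+m\quad\text{for }\rho\le\tfrac12,
\end{equation}
where $m\ge0$. Assume that $-\Delta_p^Hu=f$ and $|\nabla u|\le L$ in $B_{\rho_0}(e_n)$, and that $\Phi:=\|f\|_{L^q(B_{\rho_0}(e_n))}\le\delta$. If $\gamma\in[0,1]$ and
\begin{equation}\label{touch}
u(x)-u(e_n)\le(d(x)-1)-\gamma\,(d(x)-1)^2\quad\text{in }B_{\rho_0}(e_n),
\end{equation}
then $\gamma\le C(m+\Phi)$.
\end{lemma}

\begin{proof}
\emph{Step 1. A lower bound for $d$.} Write $x=e_n+z$ and $\tau(z)=d(e_n+z)-1$. In $B_{\rho_0}$ we have $|\tau|\le\frac12$. Since $0\notin\Omega$, \eqref{norm} gives $\tau(z)\le z_n+c_1|z|^2$. Hence Lemma \ref{approx} applies to $u(e_n+\cdot)$. Let $v$ be the function it provides, and set
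\[
w(z)=v(z)-v(0)-z_n,\qquad \e=2\sup_{B_{\rho_*}}|u(e_n+\cdot)-v|\le C\Phi .
\]
Then $w(0)=0$, $|\nabla^2w|\le C$, and, by \eqref{touch},
\begin{equation}\label{t2}
\ell(z):=z_n+w(z)-\e\le\tau(z)-\gamma\tau(z)^2\quad\text{in }B_{\rho_*}.
\end{equation}

Let $t>0$ be a small number, to be fixed at the end. Until then, constants do not depend on $t$. We may assume that $\e\le t^2$, since otherwise $\gamma\le1\le\e/t^2$ and we are done. By \eqref{t2}, $w(z)\le c_1|z|^2+t^2$. Taking $|z|=t$ shows that $|\nabla w(0)|\le Ct$. Set $b=\max\{1,\sqrt{p-1}\}$. We obtain
\begin{equation}\label{small}
|\nabla w|\le C_1t,\qquad|w|\le Ct^2\qquad\text{in }B_{(b+1)t}.
\end{equation}
In this ball $|\ell|\le\frac14$. The map $\tau\mapsto\tau-\gamma\tau^2$ is increasing on $[-\frac12,\frac12]$, and its value at $\ell+\frac\gamma4\ell^2$ does not exceed $\ell$. So \eqref{t2} implies $\tau\ge\ell+\frac\gamma4\ell^2$. Since $\ell^2\ge z_n^2-Ct^3$,
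\begin{equation}\label{dlow}
d(e_n+z)\ge1+z_n+w(z)+\tfrac\gamma4z_n^2-C\gamma t^3-\e\quad\text{in }B_{(b+1)t}.
\end{equation}

\smallskip\noindent
\emph{Step 2. Segments contained in $\Omega$.} Define
\[
|z|_p=\Big(|z'|^2+\frac{z_n^2}{p-1}\Big)^{1/2},\qquad \mathcal E_t=\{|z|_p<t\},\qquad\zeta(z)=\Big(1-\frac{|z|_p^2}{t^2}\Big)^{1/2}.
\]
For $z\in\mathcal E_t$ let $z^*=z+\mu\nabla w(z)$, where $0<\mu\le\min\{1,1/C_1\}$. Then $z^*\in B_{(b+1)t}$, and
\[
w(z^*)\ge w(z)+(\mu-C\mu^2)|\nabla w(z)|^2,\qquad(z_n^*)^2\ge\tfrac12z_n^2-\mu^2|\nabla w(z)|^2 .
\]
Let $y=(z',y_n)$ with $|y_n|\le t$. By \eqref{norm},
\[
H_0(e_n+z^*-y)\le1+z_n^*-y_n+c_1\mu^2|\nabla w(z)|^2 .
\]
If the left-hand side is less than $d(e_n+z^*)$, then $y\in\Omega$. We apply \eqref{dlow} at $z^*$, and fix $\mu$, independently of $t$, so small that the terms in $\mu^2$ are at most $\frac\mu2|\nabla w(z)|^2$. As $\zeta\le1$, we conclude that
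\begin{equation}\label{seg}
(z',y_n)\in\Omega\quad\text{whenever }z\in\mathcal E_t,\ \ |y_n|\le t,\ \ y_n>-h(z),
\end{equation}
where
\[
h=w+\tfrac\mu2\zeta|\nabla w|^2+\tfrac\gamma8z_n^2-C\gamma t^3-\e .
\]

\smallskip\noindent
\emph{Step 3. Use of the volume condition.} Fix $z_n$ with $|z_n|<t\sqrt{p-1}$, and set $\rho^2=t^2-z_n^2/(p-1)$. For $|z'|<\rho$, the vertical chord of $B_\rho$ over $z'$ is $\{|y_n|<t\zeta(z)\}$. By \eqref{seg}, the part of this chord in $\Omega$ has length at least
\[
t\zeta+\min\{h,t\zeta\}\ge t\zeta+h-\frac{h_+^2}{t\zeta}.
\]
The integral of $t\zeta$ over $\{|z'|<\rho\}$ is $\frac12|B_\rho|$. We integrate in $z'$, use \eqref{vol}, and then integrate in $z_n$. This gives
\begin{equation}\label{hineq}
\int_{\mathcal E_t}h\,dz\le Ctm+\int_{\mathcal E_t}\frac{h_+^2}{t\zeta}\,dz .
\end{equation}

\smallskip\noindent
\emph{Step 4. The quadratic errors.} Let $G=\int_{\mathcal E_t}\zeta|\nabla w|^2dz$. We claim that
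\begin{equation}\label{err}
\Big|\int_{\mathcal E_t}w\,dz\Big|+\int_{\mathcal E_t}\frac{w^2}{t\zeta}\,dz\le CtG .
\end{equation}
Use the coordinates $(z',z_n/\sqrt{p-1})$, in which $\mathcal E_t$ becomes $B_t$ and $\zeta=\zeta(r)$ is radial. Let $D(r)$ be the mean of $|\nabla w|^2$ over $\partial B_r$. The functions $\partial_iw$ differ from $\partial_i v$ by constants, so they solve \eqref{lin}. The local maximum estimate gives $D(r)\le Ct^{-n}G$ for $r\le t/2$. Therefore
\begin{equation}\label{Gstar}
t^{n-1}\int_0^t\zeta(r)D(r)\,dr\le CG .
\end{equation}

Since $H\in C^3$ away from $0$,
\[
|\A(e_n+\nabla w)-\A(e_n)-\nabla\A(e_n)\nabla w|\le C|\nabla w|^2 .
\]
By \eqref{norm}, the equation for $v$ reads $\Delta w=\div V$ in the new coordinates, with $|V|\le C|\nabla w|^2$. Hence the mean $\bar w(r)$ of $w$ over $\partial B_r$ satisfies $\bar w(0)=0$ and $|\bar w'|\le CD$. Thus
\[
\Big|\int_{B_t}w\Big|\le Ct^{n-1}\int_0^t(t-r)D(r)\,dr\le Ct^{n}\int_0^t\zeta(r)D(r)\,dr .
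\]
Next, $w(0)=0$ and the Cauchy--Schwarz inequality along rays give $\fint_{\partial B_\rho}w^2\le Ct\int_0^\rho D(r)\,dr$. Also, $\int_r^t\zeta(\rho)^{-1}d\rho=t\arccos(r/t)\le\frac\pi2t\zeta(r)$. By Fubini's theorem,
\[
\int_{B_t}\frac{w^2}{t\zeta}\le Ct^{n}\int_0^t\zeta(r)D(r)\,dr .
\]
The last two estimates and \eqref{Gstar} prove \eqref{err}.

\smallskip\noindent
\emph{Step 5. Conclusion.} We have $h_+^2\le3(w^2+\zeta^2|\nabla w|^4+\gamma z_n^4)$. By \eqref{small} and \eqref{err},
\[
\int_{\mathcal E_t}\frac{h_+^2}{t\zeta}\,dz\le CtG+C\gamma t^{n+3},
\]
and
\[
\int_{\mathcal E_t}h\,dz\ge\big(\tfrac\mu2-Ct\big)G+(c-Ct)\gamma t^{n+2}-C\e t^n .
\]
Inserting these bounds in \eqref{hineq} yields
\[
\big(\tfrac\mu2-Ct\big)G+(c-Ct)\gamma t^{n+2}\le Ctm+C\e t^n .
\]
Fix $t$ so small that $Ct\le\frac12\min\{\mu,c\}$. Then $\gamma\le C(m+\e)\le C(m+\Phi)$.
\end{proof}

\section{Proof of Theorem \ref{quant}}

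\begin{proof}
By homogeneity we may assume that $\|f\|_{L^{n,1}}\le1$, and prove \eqref{qe} without the last factor. In Steps 1 and 2 we also assume that $f\ge0$, so that $u\ge0$, and that
\begin{equation}\label{apriori}
u\le C_0\,d\quad\text{in }\Omega\quad\text{for some finite }C_0 .
\end{equation}
No estimate will depend on $C_0$. The function $u$ is locally Lipschitz continuous by \eqref{sup} and \eqref{int}.

\smallskip\noindent
\emph{Step 1. The profile.} Let $K\ge1$ be a constant to be chosen in terms of $n$, $p$ and $H$. Set $\omega_0=1/(8K)$. By \eqref{F}, there is $S_0=S_0(n,p,H,K)\ge1$ such that $KS_0^{1-p}F\le\frac18$. For $\eta\in(0,\frac14)$ define
\[
\sigma(r)=K\big(\omega(r)+S_0^{1-p}F(r)\big)+\eta\quad\text{if }r\le r_0,\qquad\sigma(r)=0\quad\text{if }r>r_0 .
\]
Then $\sigma\le\frac12$, and $r^n\sigma(r)$ is non-decreasing on $(0,r_0]$. Define $\Psi$ by
\[
\Psi(0)=0,\qquad\Psi'(r)=\exp\Big(\int_r^\infty\frac{\sigma(\rho)}\rho\,d\rho\Big).
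\]
This function is concave, $\Psi'\ge1$, and $r^{1/2}\Psi'(r)$ is non-decreasing. Hence
\begin{equation}\label{psi}
r\Psi'(r)\le\Psi(r)\le2r\Psi'(r).
\end{equation}
Since $\eta>0$, we have $\Psi(r)/r\to\infty$ as $r\to0$.

Let $r\le r_0/2$ and $\rho\in[\frac r2,\frac{3r}2]$. Then $\sigma(\rho)\ge3^{-n}\sigma(r/2)$ and $\Psi'(\rho)\ge(2/3)^{1/2}\Psi'(r)$. As $\Psi''(\rho)=-\sigma(\rho)\Psi'(\rho)/\rho$ a.e., Taylor's formula gives
\begin{equation}\label{conc}
\frac{\Psi(r+r\tau)-\Psi(r)}{r\Psi'(r)}\le\tau-\gamma\tau^2\quad\text{for }|\tau|\le\tfrac12,\qquad\text{where }\gamma=\frac{\sigma(r/2)}{4\cdot3^{n}} .
\end{equation}

\smallskip\noindent
\emph{Step 2. The touching argument.} By \eqref{apriori}, the quotient $u/\Psi(d)$ tends to $0$ at $\partial\Omega$. So it attains its maximum $S$ at some $x_0\in\Omega$. Let $r=d(x_0)$. We claim that, if $K$ is large, then
\begin{equation}\label{alt}
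\text{either}\quad S\le S_0\quad\text{or}\quad r>r_0/2 .
\end{equation}
Suppose not. Choose $\bar x\in\partial\Omega$ with $H_0(x_0-\bar x)=r$, and let $\nu=\nabla H_0(x_0-\bar x)$. Then $(\bar x,\nu,r)$ is a contact. Let $T$ be the matrix associated with $\nu$ in Section 2.1, and set
\[
k=S\Psi'(r)\ge S_0,\qquad\widetilde u(y)=\frac{u(\bar x+rTy)}{kr},\qquad\widetilde f(y)=rk^{1-p}f(\bar x+rTy).
\]
In the variable $y$ the norm is normalized, $\bar x$ becomes $0$, and $x_0$ becomes $e_n$. The function $\widetilde u$ solves the equation with datum $\widetilde f$ in the transformed set $\widetilde\Omega$, whose distance function is $d/r$. We check the hypotheses of Lemma \ref{key}.

In $W(e_n,1)$ we have $0\le\widetilde u\le\Psi(2r)/(r\Psi'(r))\le4$, by concavity and \eqref{psi}. Also $\|\widetilde f\|_{L^{n,1}}\le C$, because $k\ge1$. By \eqref{int}, $|\nabla\widetilde u|\le L$ in $B_{\rho_0}(e_n)$, where $L=L(n,p,H)$ does not depend on $K$.

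By the Hardy--Littlewood inequality and the concavity of $m\mapsto\int_0^m(f^*)^q$,
\[
\Phi=\|\widetilde f\|_{L^q(B_{\rho_0}(e_n))}\le CS_0^{1-p}F(r/2)\le C/K .
\]
Thus $\Phi\le\delta$ if $K$ is large.

For $\rho\le\frac12$, condition \eqref{D} at the contact $(\bar x,\nu,\rho r)$ gives
\[
|\widetilde\Omega\cap B_\rho|\le\tfrac12|B_\rho|+\rho^n\omega(\rho r)|B_1|\le\tfrac12|B_\rho|+C\omega(r/2).
\]

Finally, $u\le S\Psi(d)$ with equality at $x_0$. Hence \eqref{touch} holds with $\gamma$ as in \eqref{conc}.

Lemma \ref{key} now yields
\[
\frac{\sigma(r/2)}{4\cdot3^n}\le C\big(\omega(r/2)+S_0^{1-p}F(r/2)\big)\le\frac CK\,\sigma(r/2),
\]
with $C$ independent of $K$. Since $\sigma(r/2)\ge\eta>0$, this is impossible for large $K$. We fix such a $K$, and \eqref{alt} is proved.

If $r>r_0/2$, then $S\le2\|u\|_{L^\infty}/r_0$. So in both cases \eqref{sup} gives $S\le C(1+|\Omega|^{1/n}/r_0)$. Moreover $u\le S\Psi(d)\le2Sd\,\Psi'(d)$. Using \eqref{F} and letting $\eta\to0$, we obtain
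\begin{equation}\label{ub}
|u|\le C\Big(1+\frac{|\Omega|^{1/n}}{r_0}\Big)\,d\,\exp\Big(K\int_{\min\{d,r_0\}}^{r_0}\frac{\omega(\rho)}\rho\,d\rho\Big)\quad\text{in }\Omega .
\end{equation}

\smallskip\noindent
\emph{Step 3. Removal of the extra assumptions.} Let $U\in W^{1,p}_0(\Omega)$ solve $-\Delta_p^HU=|f|$. By comparison, $|u|\le U$. For small $\e>0$, let $U_\e\in W^{1,p}_0(\Omega_\e)$ solve
\[
-\Delta_p^HU_\e=\min\{|f|,1/\e\}\quad\text{in }\Omega_\e .
\]
Fix $a>0$ with $(a+1)(p-1)>n-1$. For $\bar x\in\partial\Omega$ consider
\[
\psi(x)=\beta\big(\e^{-a}-H_0(x-\bar x)^{-a}\big).
\]
This function is nonnegative in $\Omega_\e$, and there
\[
-\Delta_p^H\psi=(\beta a)^{p-1}\big((a+1)(p-1)-n+1\big)H_0(x-\bar x)^{-(a+1)(p-1)-1}.
\]
The right-hand side exceeds $1/\e$ if $\beta$ is large, independently of $\bar x$. Thus $U_\e\le\psi$. Choosing $\bar x$ as a nearest point to $x$ gives $U_\e\le C_\e(d-\e)$.

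By Lemma \ref{par}, Steps 1 and 2 apply to $U_\e$ in $\Omega_\e$. So \eqref{ub} holds for $U_\e$, with $d-\e$ in place of $d$.

The functions $U_\e$, extended by zero, are bounded in $W^{1,p}_0(\Omega)$. Each minimizes the corresponding energy, and every compact subset of $\Omega$ lies in $\Omega_\e$ for small $\e$. By lower semicontinuity, any weak limit as $\e\to0$ minimizes $\int_\Omega(\frac1pH^p(\nabla\varphi)-|f|\varphi)\,dx$ in $W^{1,p}_0(\Omega)$. It therefore equals $U$. Passing to the limit a.e. along a sequence proves \eqref{ub} for $U$, and hence for $u$.

\smallskip\noindent
\emph{Step 4. The gradient.} Given $x\in\Omega$, apply \eqref{int} in a ball centered at $x$, of radius comparable to $d(x)$ and contained in $W(x,d(x)/2)$. In this ball $d$ lies between $d(x)/2$ and $3d(x)/2$. Since $\omega\le\omega_0$, the right-hand side of \eqref{ub} is comparable there to its value at $x$. Estimate \eqref{qe} follows.
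\end{proof}

\section{Admissible domains: proof of Corollary \ref{cor}}\label{sec:ex}

\begin{proof}
(a) Every hyperplane through $\bar x$ bisects $\bar x+rE_\nu$, and this ellipsoid lies in $B_{Cr}(\bar x)$. Hence \eqref{D} holds for small $r$, with $\omega(r)=C\omega_1(Cr)$.

(b) Let $j=n-1$. Let $\phi$ be one of finitely many functions whose graphs describe $\partial\Omega$, and set $\theta=|\nabla^2\phi|$. By Sobolev's integral representation, for each ball $B'$ of radius $r$ in the domain of $\phi$ there is an affine function $\ell$ such that
\[
|\phi(x')-\ell(x')|\le C\int_{B'}|x'-y'|^{2-j}\theta(y')\,dy'\le C\int_0^{r^j}m^{\frac2j-1}\theta^{**}(m)\,dm\quad\text{in }B'.
\]
The second inequality is the Hardy--Littlewood inequality if $j\ge2$. If $j=1$, it follows from $\int_0^rm\,\theta^{**}(m)\,dm\ge\frac r2\int_0^r\theta^*$. Thus (a) applies, with $\omega_1$ equal to the sum over the charts of the moduli
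\[
\frac Cr\int_0^{r^j}m^{\frac2j-1}\theta^{**}(m)\,dm .
\]
By Fubini's theorem, their Dini integrals are at most $C\|\theta\|_{L^{(j,1)}}$.

(c) Let $\bar z=(a,b)\in\partial\mathcal C$, and choose an orthogonal matrix $R$ with $Ra=b$. The isometry $(x,y)\mapsto(R^{-1}y,Rx)$ fixes $\bar z$ and exchanges the two sides of $\partial\mathcal C$. Hence $\mathcal C$ fills exactly half of each ball $B=B_r(\bar z)$.

Let $\bar x=\Xi(\bar z)\in\overline B_1$, and let $r$ be small. Constants may now depend on $\Xi$. Up to an error $Cr^\alpha$, the density of $\Xi(\mathcal C)$ in $B_r(\bar x)$ equals that of $\mathcal C$ in the ellipsoid $\mathcal E=\bar z+\nabla\Xi(\bar z)^{-1}B_r$. The set $\mathcal E\triangle B$ lies in a spherical shell of thickness $C|\bar z|^\alpha r$. If $r\ge c|\bar z|$, this already shows that the density is at most $\frac12+Cr^\alpha$.

If $r<c|\bar z|$, let $P$ be the tangent half-space to $\mathcal C$ at $\bar z$. It bisects both $\mathcal E$ and $B$. In $\mathcal E\cup B$, the set $\mathcal C\triangle P$ lies within distance $Cr^2/|\bar z|$ of $\partial P$. Therefore
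\[
|\mathcal C\cap\mathcal E|-\tfrac12|\mathcal E|=\int(\chi_{\mathcal C}-\chi_P)(\chi_{\mathcal E}-\chi_B)\le C|\bar z|^{\alpha-1}r^{n+1}\le Cr^{n+\alpha}.
\]
Every contact of $\Omega$ is a contact of $\Xi(\mathcal C)$ or of $B_1$. So \eqref{D} holds with $\omega(r)=Cr^\alpha$.
\end{proof}

\section{Natural growth in the gradient: proof of Theorem \ref{main}}

\begin{proof}
Since $r^n\omega(r)$ is non-decreasing, $\omega(r)\le C\int_r^{2r}\omega(\rho)\,d\rho/\rho$. This tends to $0$ as $r\to0$, by \eqref{dini}. After decreasing $r_0$, we may assume that $\omega\le\omega_0$.

As in \cite{AC}, we use the substitution of Kazdan and Kramer \cite{KK},
\[
v=\int_0^ue^{\frac{\kappa\tau}{p-1}}\,d\tau\in W^{1,p}_0(\Omega).
\]
Then $\A(\nabla v)=e^{\kappa u}\A(\nabla u)$. Test \eqref{P} with $e^{\kappa u}\varphi$, where $\varphi\in C_c^\infty(\Omega)$. Since $\A(\xi)\cdot\xi=H(\xi)^p$, we find
\[
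-\Delta_p^Hv=e^{\kappa u}\big(g(x,u,\nabla u)-\kappa H(\nabla u)^p\big).
\]
By \eqref{g}, the right-hand side is bounded in absolute value by $e^{|\kappa|\|u\|_{L^\infty}}f$. Theorem \ref{quant} and \eqref{dini} give
\[
\|\nabla u\|_{L^\infty}\le e^{\frac{|\kappa|}{p-1}\|u\|_{L^\infty}}\|\nabla v\|_{L^\infty}\le c\,e^{\frac{2|\kappa|}{p-1}\|u\|_{L^\infty}}\|f\|_{L^{n,1}}^{\frac1{p-1}},
\]
which is \eqref{est}. If $\kappa=0$, then $v=u$, and the boundedness of $u$ is not used. The extension of $u$ by zero belongs to $W^{1,p}(\rn)$ and has a bounded gradient. Hence it is Lipschitz continuous in $\rn$.
\end{proof}

\end{document}
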